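# A Kosterlitz–Thouless transition for oriented percolation on critical causal triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study oriented percolation on the critical causal triangulation, the basic random lattice of two-dimensional Lorentzian quantum gravity. Vertical edges are directed upwards and open with probability $p$. Horizontal edges are undirected and open with probability $q$. For every small $q>0$ we prove that there is a phase transition of Kosterlitz–Thouless type. The critical cluster reaches height $t$ with probability asymptotic to $C_q(\log t)^{-1/2}$. Above $p_c$, finite clusters have polynomial tails, with an exponent comparable to the square of the percolation probability. When $q\to0$ and $1-p=\kappa q$, the percolation probability tends to $(1-3\kappa/4)_+^{1/3}$. The proof derives three renormalisation flow equations, with error bounds, from a spatial Markov property along extremal open paths.

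## 1 Introduction and main results

Consider the following random triangulation with vertex set $\mathbb Z\times\mathbb N$. Consecutive vertices of each level are joined by *horizontal* edges. Each vertex is joined by *vertical* edges to $1+G$ consecutive vertices of the next level, the last of which is the first one joined to its right neighbour. The variables $G$ are independent, with $\mathbb P(G=k)=2^{-k-1}$. We call this map the **critical causal triangulation**. It is the infinite-width version of the model of Ambjørn and Loll [2], and it is built on a forest of critical geometric Galton–Watson trees. See [8] for the geometry of such maps.

Vertical edges are open with probability $p$ and may only be crossed upwards. Horizontal edges are open with probability $q$ and may be crossed both ways. Let $\mathcal C$ be the cluster of the origin, $H$ its height and $\theta(p,q)=\mathbb P(H=\infty)$. All probabilities are annealed. Set $p_c=p_c(q)=\inf\{p:\theta(p,q)>0\}$.

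Corlin Marchand [7] solved the case $q=0$ when the trees have mean offspring $m>1$. The map is then hyperbolic, the exponents are mean-field, and critical clusters converge to the continuum random tree. He observed that the transition degenerates at $m=1$, and raised the problem of involving the horizontal edges. We do this at $m=1$, where the map is two-dimensional and mean-field behaviour fails.

**Results.** Our first result is the exact critical behaviour.

**Theorem 1.** *There is $q_0>0$ such that for every $q\in(0,q_0]$ we have $1-2q\le p_c\le 1-q$ and, at $p=p_c$,*
$$\mathbb P(H\ge t)\underset{t\to\infty}{\sim}\frac{C_q}{\sqrt{\log t}},\qquad \mathbb P(|\mathcal C|\ge n)\asymp\frac1{\sqrt{\log n}}.$$
*In particular $\theta(p_c,q)=0$. As $q\to0$, we have $1-p_c\sim 4q/3$ and $C_q\sim\sqrt{3/(4q)}$.*

In the supercritical phase, the exponent varies with $p$.

**Theorem 2.** *For $q\le q_0$ and $p_c<p\le1-q$, there is $\zeta=\zeta(p,q)>0$ such that*
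$$\mathbb P(t\le H<\infty)=t^{-\zeta+o(1)}\quad\text{as }t\to\infty.$$
*Moreover $\zeta=(2+O(q^c))\,q\,\theta(p,q)^2$ for an absolute constant $c>0$. Thus $\zeta\to0$ as $p\downarrow p_c$.*

Finally, the model can be solved in the weak-coupling limit.

**Theorem 3.** *Fix $\kappa>0$ and let $q\to0$ with $p=1-\kappa q$. Then*
$$\theta(p,q)\longrightarrow\Big(1-\frac{3\kappa}4\Big)_+^{1/3}.$$
*For every $s>0$ we have $\mathbb P(H\ge e^{s/q})\to\Theta(s)$, where $\Theta$ is the solution, stopped at $0$, of*
$$\Theta'=-\tfrac23\big(\Theta^3-1+\tfrac{3\kappa}4\big),\qquad\Theta(0)=1.$$

For $\kappa>4/3$, the cluster therefore dies before height $\exp((s_*+o(1))/q)$ with high probability, where
$$s_*=\frac32\int_0^1\frac{du}{u^3+3\kappa/4-1}\ \underset{\kappa\downarrow4/3}{\sim}\ \frac{\pi}{\sqrt3}\Big(\frac{3\kappa}4-1\Big)^{-2/3}.$$
This is an essential singularity with exponent $2/3$. Theorems 1 and 2 hold at fixed small $q$. The exponents $1/3$ and $2/3$ are obtained only in the limit $q\to0$.

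On $\mathbb Z^2$, the critical survival probability of oriented percolation lies between two negative powers of $t$ [9], and its exponent is unknown. Theorem 1 shows that the fluctuations of the causal geometry change the universality class. By contrast, simulations indicate that the Ising model keeps its flat exponents on causal triangulations [1]. Non-triviality of the threshold for unoriented percolation on them is proved in [6]. We know of no earlier determination of the critical behaviour of a non-trivial percolation transition on these maps.

Flows of Kosterlitz–Thouless type have been predicted for directed percolation with temporal disorder, with different exponents [11]. The exponent $2/3$ also occurs in Cardy's non-rigorous analysis of inverse-square chains [4].

**Techniques.** At scale $L$, the width of a cluster is close to a squared Bessel process of dimension $2+2a$, where $a=a(L)$ measures the speed of its two edges. The cluster also has rare macroscopic gaps, with an intensity $g=g(L)$. We prove that, as functions of $\log L$,
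$$g'\approx-(a+g)g,\qquad a'\approx-2g^2,\qquad\theta'\approx-g\theta,$$
where $\theta(L)$ is the probability of surviving to scale $L$. All the exponents come from this system.

Edge speeds and their subadditivity are classical on $\mathbb Z^2$ [10]. Following subpopulations through their diffusion limits is the point of view of [5]. Our main tool is a Markov property along extremal open paths. It is inspired by the peeling of [7] and is close in spirit to the inequalities of [3]. It shows that each additional gap costs a factor of about $g$.

**Organisation of the paper.** Section 2 gives the basic properties of the model and treats small scales. In Section 3 we state the flow equations and deduce the three theorems. The flow equations are proved in Section 4. Open problems are discussed in Section 5.

## 2 Clusters in the critical causal triangulation

We write $\varepsilon=1-p$ and assume $0<\varepsilon,q\le1/4$.

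### 2.1 Basic properties

A layer of the map is a sequence of independent triangles, each with its horizontal side on top or at the bottom with probability $1/2$. Seen from a vertical edge, it is a two-sided i.i.d. sequence. There are on average two vertical edges per vertex, on either side. Hence the strip between two levels has the following symmetries.

- Its law is invariant under horizontal shifts and reflections.
- The strip built downwards from a top vertex is the mirror image of the strip built upwards from a bottom vertex.
- The mass transport principle holds between its bottom and top lines.

Let $\rho_t(x)$ be the position at level $t$ of the rightmost vertical path from $x$, ignoring percolation. Then $\rho_t(x+n)-\rho_t(x)$ is a Galton–Watson process with mean $n$ and variance $2nt$.

For a set $A$ at level $0$, let $\xi^A_t$ be the set reached from $A$ at level $t$ without using the horizontal edges of level $0$. Define
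$$W_t=\xi_t^{\mathbb Z},\qquad S_t=\{x:\xi_t^{\{x\}}\ne\emptyset\},\qquad r_t(x)=\max\xi_t^{(-\infty,x]},\qquad l_t(x)=\min\xi_t^{[x,\infty)}.$$
Let $\tau_n$ be the extinction time of $\xi^{[1,n]}$, and put
$$v_t(n)=\mathbb P(\tau_n\le t)=\mathbb P(S_t\cap[1,n]=\emptyset),\qquad M_t=\sum_{n\ge1}v_t(n).$$
By stationarity of $S_t$, the function $v_t$ is non-increasing and convex. We set $v_t(n)=1$ for $n\le0$.

A path uses one vertical edge in each layer. The layerwise maximum or minimum of two open paths is an open path, since each horizontal segment that it needs is contained in one of the two original ones. We refer to this as *planarity*. It implies that $\xi_t^{(-\infty,x]}=W_t\cap(-\infty,r_t(x)]$. It also implies that on $\{\tau_n>t\}$ the set $\xi_t^{[1,n]}$ equals $W_t\cap[l_t(1),r_t(n)]$ and contains both ends of this interval. We call the interval the *hull*, and $X^n_t=r_t(n)-l_t(1)+1$ its width.

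Mass transport gives $\mathbb E[r_t(x+1)-r_t(x)]=1$. Hence $A_t:=\mathbb E X_t^n-n$ does not depend on $n\in\mathbb Z$. For $p=1$ we have $A_t=t(1+2q/(1-q))$.

Let $\mathcal E_t=r_t(0)-\xi_t^{(-\infty,0]}\subset\mathbb N$ be the cluster of a half-line seen from its edge. Let $\mathcal E_t^*$ be the analogous set when all arrows are reversed, that is, the set of bottom vertices connected to a half-line of level $t$, seen from its edge. Flipping the strip only exchanges the conventions on horizontal edges at the two extreme levels. So $W_t$ and $\mathcal E_t$ are obtained from copies of $S_t$ and $\mathcal E_t^*$ by spreading along the open horizontal edges of one level. This moves the ends of a given interval by geometric amounts.

Let $r'$ be the right edge map of the strip between levels $s$ and $s+t$. *Restarting* at time $s$ means replacing $r_{s+t}(0)$ by $r'(r_s(0))$, which is at least as large. Let $D_{s,t}$ be the mean difference.

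**Lemma 2.1.** *With $\mathcal E_s$ and $\mathcal E_t^*$ independent,*
$$A_{s+t}=A_s+A_t-2D_{s,t},\qquad D_{s,t}=\sum_{n\ge0}\mathbb P(n\notin\mathcal E_s+\mathcal E^*_t).$$
*The terms with $n\ge n_0$ sum to $\mathbb E\big(r'(r_s(0)-n_0)-r_{s+t}(0)\big)_+$.*

*Proof.* For the first identity, restart both edges. For a vertex $y$ of level $s+t$, let $B_y$ be the set of vertices of level $s$ connected to $[y,\infty)$, and let $n=r_s(0)-\min B_y$. Then $n\ge n_0$ if and only if $y\le r'(r_s(0)-n_0)$. Also $y>r_{s+t}(0)$ if and only if $B_y$ misses $\xi_s^{(-\infty,0]}$. Sum over $y$, and transport the mass of $y$ to $\min B_y$. ∎

### 2.2 A spatial Markov property

**Lemma 2.2.** *Let $F$ be $S_t$, $\mathcal E_t$ or $\mathcal E^*_t$. Conditionally on $F\cap(-\infty,k]$, on the event $k\in F$, the set $(F-k)\cap[1,\infty)$ stochastically dominates $S_t\cap[1,\infty)$.*

*Proof.* Take $F=\mathcal E_t$. Let $y=r_t(0)-k$ and let $\pi$ be the rightmost open path from $(-\infty,0]$ to $y$. The *shape* of a path is its starting point together with its horizontal displacement at each level.

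Sum a function of the map over all paths of a given shape, open or not. The expectation is $2^t$ times the expectation in a model made of independent layers glued according to the shape, each being a two-sided i.i.d. sequence seen from the edge of the path. In this model, the part strictly to the left of the path is independent of the rest. By planarity, the event that the path is $\pi$ and the set $F\cap[0,k]$ depend only on the rest. So, given $F\cap[0,k]$ and the shape of $\pi$, the triangles and edges to the left of $\pi$ are i.i.d.

Now take another strip, built downwards from a top vertex $y$. Descend from $y$ with the same shape, using in each layer the rightmost edge into the current vertex. The part to the left of this path is also i.i.d., so we may identify it with the part to the left of $\pi$. Suppose that $y'<y$ is reached from level $0$ in the new strip. The minimum of such a path and $\pi$ is an open path from $(-\infty,0]$ to $y'$ in the original strip. Hence $F$ beyond $k$ contains a copy of $W_t$, and so a copy of $S_t$.

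The same argument with reversed arrows applies to $\mathcal E_t^*$. For $S_t$, also replace the half-line by the whole line. ∎

By reflection, the lemma also applies to $S_t$ read from right to left.

### 2.3 First estimates

**Lemma 2.3.** *The sequence $1-v_t(1)$ is supermultiplicative. If $1-v_t(t)\ge w$, then for all $n,k\ge1$,*
$$v_t(n)\le Ce^{-cw^2n/t},\qquad\mathbb P\big(|r_t(0)-\rho_t(0)|>kt/w^2\big)\le Ce^{-ck}.$$
*The second bound also holds for $l_t(0)$.*

*Proof.* For the first claim, keep one point of the cluster at an intermediate time.

Write $r^+,l^+$ for the edges at $p=1$. Cut $[1,n]$ into blocks of length $Ct/w$, and take an interval of length $t$ in the middle of each. Until it vanishes, the distance between an edge $r^+$ and a path $\rho$ on its right is a Galton–Watson process with geometric emigration. The same holds on the left. By Doob's inequality, with probability at least $w/2$ the interval survives to time $t$ while its cluster stays strictly between the paths $\rho$ from the ends of its block. These events are independent, which gives the bound on $v_t(n)$.

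Finally $r_t(0)\le r_t^+(0)$, and $r_t(0)\ge l_t^+(-n)$ if $[-n,0]$ survives. The distances from these to $\rho_t(0)$ are geometric Galton–Watson processes with immigration, which have exponential tails at scale $t$. Take $n=ckt/w^2$. ∎

**Lemma 2.4.** *If $A_t<t$ for some $t\ge1$, then $\theta(p,q)=0$.*

*Proof.* Replace the cluster by its hull every $t$ steps. The widths form a Markov chain. By Lemma 2.3, its increment from $n$ has mean $A_t+o(1)$, second moment $2tn+O(\sqrt n)$ and third absolute moment $O(n^{3/2})$. So $n^\beta$ has drift $\beta n^{\beta-1}(A_t-(1-\beta)t+o(1))$, which is negative for small $\beta>0$ and large $n$. The chain thus returns to a bounded set until it dies, and it dies almost surely. ∎

**Lemma 2.5.** *Fix $K$ and $C_0$. As $q\to0$, uniformly in $q/K\le\varepsilon\le Kq$ and $1\le t\le\varepsilon^{-C_0-1}$,*
$$v_t(1)\le\varepsilon^{1-o(1)},\qquad\frac{A_t}t=1+2q-\varepsilon+O(\varepsilon^{2-o(1)}),\qquad\frac{M_t}t=\frac\varepsilon2+O(\varepsilon^{3/2-o(1)}).$$

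*Proof.* For the first bound we may remove the horizontal edges. We use the following result of [7, Sections 2.2 and 3.1], valid for mean offspring $m>1$. The cluster has an exploration whose heights form a random walk. Its steps are at most $1$, equal $1$ with probability $p$, and are at most $-k$ with probability at most $\varepsilon/k$ for $k\ge1$. All vertices visited before the walk becomes negative belong to the cluster.

With steps truncated at $-t$, this walk has drift at least $1/2$, so it visits each height at most twice on average. It therefore becomes negative before reaching $t$ with probability at most $C\varepsilon\log(2+t)$. Let $m\downarrow1$.

Next, a direct computation gives $A_1=1+2q/(1-q)-\varepsilon/(1-\varepsilon)$. If $n\notin\mathcal E_s+\mathcal E^*_t$, then $n$ lies in neither set. By Lemma 2.2 this has probability at most $v_s(1)v_t(1)$. By Lemmas 2.1 and 2.3, values $n>(s+t)\log^2\varepsilon$ can be ignored. So $D_{s,t}\le\varepsilon^{2-o(1)}(s+t)$. Halving $t$ repeatedly gives the second estimate.

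For the third, $M_1=\varepsilon/2+O(\varepsilon^2)$. Let $|s-t|\le1$ and $X=X^n_s$. We have $M_{s+t}-M_s=\sum_n\mathbb P(s<\tau_n\le s+t)$, where again $n>t\log^2\varepsilon$ can be ignored. Suppose that the copy of $S_t$ at level $s$ meets the hull of a surviving cluster but not the cluster. Then it misses $l_s(1)$, and its next point is not in $W_s$. This has probability at most $v_t(1)v_s(1)$. Thus
$$\mathbb P(s<\tau_n\le s+t)=\mathbb E\,v_t(X\vee1)+O(\varepsilon^{2-o(1)}).$$

Let $X^0$ be the width for $p=1$, $q=0$. Its one-step kernel from $n$ to $j$ is $\binom{n+j-2}{j-1}2^{-(n+j-1)}$, which is symmetric. So $\sum_n\mathbb Ev_t(X^0)=M_t$ and $\sum_n\mathbb P(X^0\le2k)\le2k$. Both $X$ and $X^0$ are at most the width for $(1,q)$, so the second estimate gives $\mathbb E|X-X^0|\le C\varepsilon s$. By convexity,
$$|v_t(X\vee1)-v_t(X^0)|\le Cv_t(1)\big(\mathbf 1_{X^0\le2k}+|X-X^0|/k\big).$$
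Taking $k=\varepsilon^{1/2}t$ gives $M_{s+t}=M_s+M_t+O(\varepsilon^{3/2-o(1)}t)$. We conclude by halving. ∎

## 3 The flow equations and the phase transition

Let $e_L$ be a geometric variable on $\{0,1,\dots\}$ with mean $L$, independent of everything else. Different occurrences in a sum are independent. For a function $F$ of time, write $F^L=\mathbb EF(e_L)$. Since $\mathbb Ez^{e_L}=(1+L(1-z))^{-1}$, we have
$$L\partial_LF^L=\mathbb EF(e_L+e_L')-F^L,\qquad LF^L-hF^h=(L-h)\,\mathbb EF(e_L+e_h).\tag{3.1}$$
Define
$$g(L)=\frac{M^L}L,\qquad a(L)=\frac{A^L}L-1,\qquad\theta(L)=\mathbb P(H\ge e_L).$$
Primes on these functions denote derivatives in $\ell=\log L$. With $D(L,h)=\mathbb ED_{e_L,e_h}$, Lemma 2.1 and (3.1) give
$$a'=-\frac{2D(L,L)}L,\qquad D(L,h)=\frac{Lh}{2(L-h)}\big(a(h)-a(L)\big).\tag{3.2}$$
In particular $a$ is non-increasing and $a\le A_1-1\le3q$.

Put $L_0=\varepsilon^{-C_0}$. By Lemmas 2.3 and 2.5, for $L\le L_0$,
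$$g=\tfrac\varepsilon2+O(\varepsilon^{3/2-o(1)}),\qquad a=2q-\varepsilon+O(\varepsilon^{2-o(1)}),\qquad1-\theta\le\varepsilon^{1-o(1)}.\tag{3.3}$$

**Proposition 3.1.** *There are absolute constants $c,C_0>0$ with the following property. Fix $K$, let $q$ be small enough and let $q/K\le\varepsilon\le Kq$. Suppose that*
$$g\le q^{3/4},\qquad a\ge-3g,\qquad\theta^2\ge g\qquad\text{on }[L_0,L].\tag{R}$$
*Then $g,a,\theta$ are continuous in $(p,L)$ at this point, and*
$$g'=-(a+g)g+O\big(g^{1+c}(|a|+g)\big),\qquad a'=-2g^2+O\big(g^{1+c}(|a|+g)\big),\qquad\theta'=-g\theta+O(g^{1+c}\theta).$$

We postpone the proof to Section 4. Without error terms, the system conserves $(a+2g)/\theta^2$ and $(a-g)\theta$. We first record two consequences.

**The regime $a\ge0$.** As long as $a\ge0$ and (R) holds, we have $g'\le-(a+g)g/2$. So $g$ decreases and $\int g^{1+c}d\ell\le Cq^c$. The logarithmic derivative of $(a+2g)/\theta^2$ is $O(g^{1+c})$. With (3.3), this gives
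$$(a+2g)/\theta^2=2q\,(1+O(q^c)).\tag{3.4}$$
Hence (R) holds as long as $a\ge0$. If $a\ge0$ at all scales, then $g\to0$ and the left side of (3.4) has a limit $\Lambda$.

**Trapping.** Suppose that $a_1:=a(L_1)\ge10g_1:=10g(L_1)$ for some $L_1\ge L_0$. While $a\ge a_1/2$, we have $g\le g_1e^{-a_1(\ell-\ell_1)/4}$. So the total decrease of $a$ is at most $6g_1^2/a_1+Cg_1^{1+c}<a_1/2$. Therefore $a\ge a_1/2$ for ever, and
$$\theta(p,q)\ge\theta(L_1)\,e^{-Cg_1/a_1}>0.\tag{3.5}$$

**Proof of Theorem 3.** Put $s=q\ell$. By (3.3), Proposition 3.1 and Gronwall's lemma, $(g/q,a/q,\theta)$ converges to the solution of
$$G'=-(\alpha+G)G,\qquad\alpha'=-2G^2,\qquad\Theta'=-G\Theta,\qquad(G,\alpha,\Theta)(0)=(\kappa/2,\,2-\kappa,\,1).$$
The convergence holds on every compact interval where $\Theta>0$. Indeed, the conserved quantities give
$$\alpha+2G=2\Theta^2,\qquad(\alpha-G)\Theta=2-3\kappa/2,$$
so (R) holds there with room to spare. Eliminating $\alpha$ and $G$ gives the equation for $\Theta$. Monotonicity of $\mathbb P(H\ge t)$ allows us to pass from geometric to deterministic times, and to treat $s\ge s_*$.

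If $\kappa\ge4/3$, then $\Theta$ tends to $0$, and so does $\theta(p,q)$. If $\kappa<4/3$, then as $s\to\infty$ we have $\Theta^3\to1-3\kappa/4$ and $\alpha/G\to+\infty$. We conclude with (3.5). ∎

**Proof of Theorem 1.** For $\kappa>4/3$, the function $\alpha$ becomes negative before $s_*$. For small $q$ we then have $A_t<t$ for some $t$, and $\theta(p,q)=0$ by Lemma 2.4. With Theorem 3, this gives $1-p_c\sim4q/3$.

For $p>p_c$, Lemma 2.4 shows that $A_t\ge t$ for all $t$. By continuity of $A_t$, this also holds at $p_c$. So for $p\in[p_c,1-q]$ we have $a\ge0$ at all scales, and $a$ decreases to a limit $\zeta\ge0$.

Take $p=p_c$. If $\zeta>0$, then $a>10g$ at some scale. By continuity this remains true for a slightly smaller $p$, and (3.5) contradicts the definition of $p_c$. Thus $\zeta=0$.

Let $B=(a-g)\theta$. Then $B\to0$ and $|B'|\le Cg^{1+c}(a+g)\theta\le Cg^c|g'|\theta$. Integrating from $\ell$ to infinity gives $|B|\le Cg^{1+c}\theta$, that is, $a\sim g$. Hence $g'\sim-2g^2$ and $g\sim1/(2\ell)$. Finally,
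$$\theta(L)^2\sim\frac{3g}\Lambda\sim\frac3{2\Lambda\log L}.$$
By monotonicity, $\mathbb P(H\ge t)$ has the same asymptotics, with $C_q^2=3/(2\Lambda)\sim3/(4q)$.

The mean number of vertices of $\mathcal C$ below height $t$ is $O(t^2)$. So $\mathbb P(H\ge n)\le\mathbb P(|\mathcal C|\ge n)\le\mathbb P(H\ge n^{1/3})+Cn^{-1/3}$. ∎

**Proof of Theorem 2.** By (3.4), $\zeta=\Lambda\,\theta(p,q)^2$, which is positive. Since $g'/g\to-\zeta$, we have $g=L^{-\zeta+o(1)}$. Let $\varphi(t)=\mathbb P(t\le H<\infty)$. Integrating $\theta'$ gives $\varphi^L=L^{-\zeta+o(1)}$.

The upper bound follows from $\varphi(t)\le C\varphi^t$. For the lower bound, use $\varphi^L\le\varphi(t)+L^{-1}\sum_{k<t}\varphi(k)$ with $t=L^{1-\eta}$, recall that $\zeta<1$, and let $\eta\to0$. The last claim follows from the right-continuity of $\theta(\cdot,q)$. ∎

## 4 Proof of the flow equations

Fix $L\ge L_0$ satisfying (R). We also assume that on $[L_0,L)$,
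$$|g'|\le q^{1/2}g\qquad\text{and}\qquad\sup_n\partial_\ell v^L(n)\le2g.\tag{B}$$
We will show that these inequalities are strict at $L$. By continuity, (B) then holds as long as (R) does. Our assumptions also hold at every smaller scale above $L_0$, so everything we prove applies there too.

**Conventions.** Put $\gamma=g(L)$.

- We write $x\preceq y$ for $x\le\gamma^{-o(1)}y$, where $o(1)\to0$ as $q\to0$, uniformly in $p$ and $L$.
- A length is *mesoscopic* if it is of the form $L\gamma^C$, rounded to an integer, with $C>0$ an absolute constant.
- Only finitely many such $C$ occur, and $C_0$ is chosen much larger than all of them.

By (B) and (3.3), $L\gamma^{C_0}$ is bounded below and $g(h)=\gamma^{1+o(1)}$ for mesoscopic $h$. Horizontal spreading at one level is then invisible at mesoscopic scales. So the estimates below on gaps of $\mathcal E$ and of $\mathcal E^*$ transfer from one to the other.

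### 4.1 A priori estimates

Let $b$ be mesoscopic. An interval $J$ is *bad* for a set $F$ if $F$ misses at least a third of the subintervals of $J$ of length $b$.

**Lemma 4.1.** *Let $F$ be as in Lemma 2.2.*

1. *Given $k$ disjoint intervals, the probability that they are all bad for $F$, with a point of $F$ between any two consecutive ones, is at most $(3v_t(b))^k$. This also holds conditionally on $F$ up to one of its points preceding the intervals.*
2. *Suppose that $1-v_t(1)\ge\gamma^{2/3}$. Fix a set $F'$ and an interval $J$. Outside an event of probability $\exp(-\gamma^{-1/4})$, if $F\cap F'\cap J=\emptyset$, then every subinterval of $J$ of length at least $b/\gamma^2$ is bad for $F$ or for $F'$.*

*Proof.* The first item follows from Markov's inequality and Lemma 2.2, applied at the first point of $F$ after each interval.

For the second, read $F$ from left to right. After each point of $F$, the next point of $F'$ lies in $F$ with conditional probability at least $\gamma^{2/3}$. So, outside the stated event, if the two sets are disjoint in $J$, they alternate at most $1/\gamma$ times there. Then at most $b/\gamma$ intervals of length $b$ meet both. ∎

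**Lemma 4.2.** *Let $T=L\log^4(1/\gamma)$ and let $x$ be mesoscopic.*

1. *For $t\le2T$, we have $v_t(x)\preceq\gamma$ and $1-v_t(1)\ge\gamma^{2/3}$.*
2. *If $x\le L\gamma^3$ and $h=x/\gamma^2$, then $v^h(x)\ge\gamma^{3/2}$.*
3. *For every $n$, $\ \mathbb P(\tau_n>e_L,\ X^n_{e_L}\le L\gamma^{15})\le\gamma^{10}$.*

*Proof.* We have $\mathbb P(t<\tau_n\le2t)\le C\,\mathbb P(e_t<\tau_n\le e_t+e'_t)$. By (3.1), (B) and Lemma 2.5, this is $\preceq\gamma$ for $t$ between a mesoscopic length and $L$. Also $v_t(t)\le Cv^t(t)\le Cg(t)$ for $1\le t\le L$. Summing over dyadic times gives the first bound of item 1 for $t\le2L$.

For the second bound, note that $\gamma^{1/2}\le\theta(L)\le\gamma+\mathbb P(H\ge L\gamma)$ and $\mathbb P(H\ge t)\le2(1-v_t(1))$. Subtract the same dyadic sum.

By Lemma 2.3,
$$hg(h)=\sum_nv^h(n)\le x+h\gamma^{-1/4}v^h(x)+h\gamma^{10}.$$
This gives item 2.

Take $x=L\gamma^{15}$ and $h=x/\gamma^2$. Let $U$ be an independent time whose atoms are at most $C/L$. Then item 2 gives
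$$\gamma^{3/2}\,\mathbb P(\tau_n>U,\ X^n_U\le x)\le\mathbb P(U<\tau_n\le U+e_h)\le Ch/L.$$
This proves item 3, and the same bound for any such $U$.

It remains to extend item 1 from $2L$ to $2T$. Suppose it holds up to $t\ge L$. Let $U$ be uniform on $[t/2,t]$, and let $b=L\gamma^{18}$. If $t<\tau_n\le3t/2$, the cluster at time $U$ is non-empty and misses an independent copy of $S_t$. Apply Lemma 4.1 to the rightmost $L\gamma^{15}$ points of its hull. We get
$$\mathbb P(t<\tau_n\le3t/2)\le6v_t(b)+2\gamma^{10}\qquad\text{for all }n.$$
Taking $n=b$ shows that $v_t(b)+\gamma^{10}$ is multiplied by at most $7$ at each step. Only $O(\log\log(1/\gamma))$ steps are needed, so the total of these probabilities is $\preceq\gamma$. ∎

**Tails.** Lemma 2.3 now applies with $w=1/2$ for $t\le2T$, and with $w=\gamma^{\lceil t/T\rceil}$ beyond. Negative powers of this $w$ grow much more slowly than $\mathbb P(e_L\ge t)$ decays. Hence $g,a,\theta$ are smooth near $L$ and jointly continuous in $(p,L)$.

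Moreover, $e_L\le T$, and all displacements up to time $2T$ are $\preceq L$, outside events whose contribution to any moment is smaller than every power of $\gamma$. The same holds for $e_h$ with $h$ in place of $L$. In the sums defining $M^L$ and $D(L,L)$, only $n\le L\log^6(1/\gamma)$ matters. We use these facts without further mention.

### 4.2 Gaps and intersections

Write $e=e_L$, $\mathcal E=\mathcal E_{e}$ and $\mathcal E^*=\mathcal E^*_{e_L'}$. Let $S=S_{e_{L'}}$ for some $L'\in[L\gamma,L]$. The next lemma says that tiny isolated pieces of these sets are rare, because they would die quickly.

**Lemma 4.3.** *Let $z$ be the first point of $S$ in $[0,\infty)$. For every mesoscopic $y$ there is a mesoscopic $x$ such that each of $\mathcal E$, $\mathcal E^*$ and $S-z$ meets $(x,y)$ with probability at least $1-\gamma^{10}$.*

*Proof.* Let $h=x/\gamma^2$. Suppose that $\mathcal E$ misses $(x,y)$. With conditional probability at least $\gamma^{3/2}$, its first $x+1$ sites die within an additional time $e_h$. In that case, restarting at time $e$ gains at least $r'(r_e(0))-r'(r_e(0)-y)$. By Chebyshev's inequality, this exceeds $y/2$ except with probability $Ch/y$. Since $D(L,h)\le h$ by (3.2), we get
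$$\tfrac y2\big(\gamma^{3/2}-Ch/y\big)\,\mathbb P(\mathcal E\cap(x,y)=\emptyset)\le h.$$
This settles $\mathcal E$, and hence $\mathcal E^*$.

For $S$, put $m=y\gamma^{12}$. A given point starts a gap of length at least $y/2$ with probability at most $2/y$. So the case $z\le2m$ contributes $O(\gamma^{12})$. The case $z>L/\gamma$ is negligible. Otherwise $z$ begins an *islet*: a subset of $S$ of diameter at most $x$, with no other point of $S$ within distance $2m$. Let $d$ be the density of islets. It suffices to show that $dL/\gamma\le\gamma^{11}$ for small enough $x$.

Put a strip of height $e_h$ below $S$. The set $W_{e_h}$ misses a given islet with probability at least $\gamma^{3/2}/2$. Except with probability $Ch/m$, at least $m/2$ intervals of length $m$ at the bottom have a hull which meets $S$ exactly in this islet. By mass transport,
$$\tfrac m2\,d\,\big(\tfrac12\gamma^{3/2}-Ch/m\big)\le\mathbb P\big(S\text{ meets the hull of }[1,m]\text{ but not its cluster}\big).$$
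The right side equals $\mathbb Ev_{e_h+e_{L'}}(m)-\mathbb Ev^{L'}(X^m_{e_h})$. By convexity this is at most $h/L'+C\sqrt{h/m}$, which is smaller than any given power of $\gamma$ for suitable $x$. ∎

We now fix $y_4=L\gamma^{15}$ and $y_3=y_4\gamma^{11}$. We choose $y_2$ and then $y_1$ so that Lemma 4.3 holds with $(x,y)=(2y_i,y_{i+1})$. Put $b=y_1\gamma^2$ and $J_i=[y_i,2y_i]$ for $i=1,2,3$. Lemmas 4.1–4.3 give the following.

> $(\star)$ For each of the sets $\mathcal E$, $\mathcal E^*$ and $S-z$, the probability that $J_1,J_2,J_3$ are all bad is $\preceq\gamma^3$.

**Lemma 4.4.** *For $n\ge y_4$ we have $\mathbb P(n\notin\mathcal E+\mathcal E^*)\preceq\gamma^2$. Consequently $|a'|\preceq\gamma^2$ and, for mesoscopic $h$,*
$$a(h)-a(L)\preceq\gamma^2,\qquad D(L,h)\preceq h\gamma^2.$$

*Proof.* The event says that $\mathcal E$ and $n-\mathcal E^*$ are disjoint. By $(\star)$ and Lemma 4.1, outside an event of probability $\preceq\gamma^3$ it implies that
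$$\text{some }n-J_i\text{ is bad for }\mathcal E,\quad\text{and some }n-J_j\text{ is bad for }\mathcal E^*.\tag{4.1}$$
These two events are independent, and each has probability $\preceq\gamma$. The consequences follow from (3.2), applied at all scales between $h$ and $L$, and from (3.3) below $L_0$. ∎

**Lemma 4.5.** *Place $S$ at level $e$. The probability that $\tau_n>e$ and that $S$ meets the hull of $\xi_e^{[1,n]}$ but not the cluster itself is $\preceq\gamma^3$.*

*Proof.* Let $[l,r]$ be the hull. By Lemma 4.2 we may assume that its width exceeds $y_4$. Seen from either end, $W_e$ inside the hull is an initial part of a copy of $\mathcal E$. By $(\star)$ and Lemma 4.1, we may assume that some $l+J_i$ and some $r-J_j$ are bad for $S$.

Let $z$ be the first point of $S$ in $[l+3y_3,\infty)$. If $z>r-5y_3$, then a gap of $S$ of length at least $y_4/2$ has an end within $5y_3$ of $l$ or $r$. This has probability $O(y_3/y_4)$. So assume $z\le r-5y_3$. By $(\star)$ for $S-z$, we may assume that some $z+J_k$ is bad for $W_e$.

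Condition on the strip below level $e$ and on $S$ up to $z$. By Lemma 4.1, the interval $r-J_j$ is bad for $S$ with probability $\preceq\gamma$. Next, $S-l$ is independent of the strip and determines $z-l$. So, given $S-l$, the interval $z+J_k$ is bad for $W_e$ with probability $\preceq\gamma$. Finally, $l+J_i$ is bad for $S$ with probability $\preceq\gamma$. ∎

### 4.3 The equations for $g$ and $\theta$

We first compare widths with diffusions. Fix $1\le n<z\preceq L$, and write
$$\tau=\tau_n,\qquad X_t=X_t^n,\qquad Y_t=l_t(z)-r_t(n)-1.$$
With $a=a(L)$, let
$$\mathcal L=x\partial_x^2+(1+a)\partial_x+y\partial_y^2-(1+a)\partial_y.$$

**Lemma 4.6.** *Let $f$ be a function on $\mathbb R^2$ whose derivatives of order $j=1,2,3$ are bounded by $\lambda(1+|y|/L)m^{1-j}$, for some mesoscopic $m$.*

1. *If $f$ does not depend on $y$, then*
$$\mathbb E[(f-L\mathcal Lf)(X_e);\,\tau>e]=f(n)-f(0)v^L(n)+O(\lambda L\gamma^{2-o(1)}).$$
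2. *If $f$ vanishes for $y\le0$ and $n$ is at least mesoscopic, then*
$$\mathbb E[(f-L\mathcal Lf)(X_e,Y_e);\,\tau>e]=f(n,Y_0)+O(\lambda L\gamma^{1-o(1)}).$$

*Proof.* Item 1 is exact for constants, so we may assume that $f$ vanishes at the origin. Take $h$ mesoscopic and much smaller than $m$. Let $T_j$ be the partial sums of independent copies of $e_h$. Let $N\ge1$ be independent, with $\mathbb P(N>j)=\omega^j$ and $\omega=1-h/L$. Then $T_{N-1}$ equals $0$ with probability $h/L$, and otherwise has the law of $e$.

Let $\sigma$ be the first $j$ with $\tau\le T_j$, and put $f_j=f(X_{T_j},Y_{T_j})$. Then
$$\mathbb E[\omega^\sigma f_\sigma]-f_0=\sum_{j\ge0}\omega^j\,\mathbb E[\omega f_{j+1}-f_j;\,j<\sigma].\tag{4.2}$$
In the $j$-th term, restart the three edges at time $T_j$. By Lemma 4.4, the total cost is $\preceq\lambda(L/h)D(L,h)\preceq\lambda L\gamma^2$.

From a state $(x,y)$ with $x\ge1$, the restarted increments have means $\pm h(1+a(h))$. By Lemma 2.3, they differ by $O(h)$ in every $L^k$ from centred Galton–Watson increments. When $y\ge0$, the latter are uncorrelated, with variances $2hx$ and $2hy$. In all cases the third absolute moments are $O((h(h+x+|y|))^{3/2})$. When $y<0$, the assumptions on $f$ make the second moments involving $Y$ irrelevant.

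Apply Taylor's formula and use $a(h)-a\preceq\gamma^2$. For $h$ small enough, the conditional mean of the restarted $\omega f_{j+1}-f_j$ is
$$(h/L)(L\mathcal Lf-f)+O(\lambda h\gamma^{2-o(1)}).$$
So the right side of (4.2) equals $-\mathbb E[(f-L\mathcal Lf)(X_e,Y_e);\tau>e]+O(\lambda L\gamma^{2-o(1)})$.

We have $\mathbb E\omega^\sigma=v^L(n)+O(h/L)$, which proves item 2. For item 1, let $[l,r]$ be the hull at time $T_{\sigma-1}$, and let $l',r'$ be the edge maps of the next step. The cluster dies during this step, so
$$X_{T_\sigma}\le r'(l-1)-l'(l)+1\le r'(r)-l'(l)+1.$$
The last quantity exceeds $X_{T_\sigma}$ by the restart error. The middle one is $O(h)$ in every $L^k$ at each step. Hence $\mathbb E[\omega^\sigma|X_{T_\sigma}|]\preceq L\gamma^2$, which completes the proof. ∎

Let $w$ be obtained from $v^{L'}$ by making it constant on $[0,y_4]$ and mollifying at scale $y_4\gamma^{11}$. It is non-increasing, $\sup w\preceq\gamma$, and $\int_0^\infty w=L'g(L')+O(L\gamma^{10})$.

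Let $P_t^{(\nu)}$ be the semigroup of $x\partial_x^2+\nu\partial_x$ on $[0,\infty)$, a time-changed squared Bessel process of dimension $2\nu$. It satisfies $\partial_xP^{(\nu)}_t=P_t^{(\nu+1)}\partial_x$. Define
$$f=\int_0^\infty L^{-1}e^{-t/L}P_t^{(1+a)}w\,dt,\qquad\text{so that}\qquad f-L\mathcal Lf=w.$$
This function is non-increasing, and its derivatives are bounded by those of $w$. Also $x^{1+a}f'(x)=L^{-1}\int_0^xu^a(f-w)\,du$, so $|f'|\preceq\gamma/L$. Extend $f$ to $x<0$ with bounds of the same kind. Lemmas 4.5, 4.2(3) and 4.6(1) give, for $n\preceq L$,
$$\mathbb P(e<\tau_n\le e+e_{L'})=f(n)-f(0)v^L(n)+O(\gamma^{3-o(1)}).\tag{4.3}$$

**The shape of $v^L$.** The decreasing solution of $xk''+(1+a)k'=k$ with integral $1$ is
$$k_a(x)=\frac1{\Gamma(1-a)}\int_0^\infty t^{-1-a}e^{-t-x/t}\,dt.$$
Take $L'=L\gamma^{1/4}$ and $L\gamma^{1/8}\le n\preceq L$. Beyond $L\gamma^{1/8}$, both $v^{L'}$ and $w$ are negligible. By the product form of the Green function, $f(n)$ is therefore a constant multiple of $k_a(n/L)$, up to a negligible error.

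By (3.1), the left side of (4.3) equals $L'(v^L(n)-v^{L'}(n))/(L-L')$. Since $f(0)v^L(n)\preceq\gamma^2$, we get $v^L(n)=\beta k_a(n/L)+O(\gamma^{7/4-o(1)})$ for some $\beta$. The values $n<L\gamma^{1/8}$ contribute $\preceq L\gamma^{9/8}$ to $\sum_nv^L(n)=\gamma L$. Summing over $n$ thus identifies $\beta$, and
$$v^L(n)=\gamma k_a(n/L)+O(\gamma^{9/8-o(1)})\qquad\text{for }L\gamma^{1/8}\le n\preceq L.\tag{4.4}$$

**The equations.** Now take $L'=L$. Started from $0$, the diffusion has at time $s$ a Gamma law with shape $1+a$ and scale $s$. Moreover
$$\frac1{\Gamma(1-a)}\iint e^{-s-t}\,t^{-1-a}(1+s/t)^{-1-a}\,ds\,dt=1.$$
So (4.4) gives $f(0)=\gamma(1+O(\gamma^{1/9}))$. By (3.1), the left side of (4.3) is now $\partial_\ell v^L(n)$. In particular it is less than $2\gamma$ for all $n$.

Integrating $f-L\mathcal Lf=w$ over $(0,\infty)$ gives $\int f=\int w-aLf(0)$. Summing (4.3) over $n$ therefore yields
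$$g'=-(a+\gamma)f(0)+O(\gamma^{3-o(1)}).$$

Finally $\theta(L)=1-\mathbb Ev^L(n)$, where $n$ is the size of the horizontal cluster of the origin. Since $|f(n)-f(0)|\preceq n\gamma/L$, (4.3) gives
$$\theta'=-f(0)\theta+O(\gamma^{3-o(1)}).$$
As $\theta\ge\gamma^{1/2}$, these are the first and third equations of Proposition 3.1. They also show that (B) is strict at $L$.

### 4.4 The equation for $a$

If $a>\gamma^{1/2}$, the second equation follows from $|a'|\preceq\gamma^2$. So assume $a\le\gamma^{1/2}$, and write $k=k_0$. We need the law of the gaps behind an edge.

**Lemma 4.7.** *There is $c>0$ such that, for $L\gamma^c\le u,n\preceq L$,*
$$\mathbb P(\mathcal E\cap[u,u+n]=\emptyset)=\gamma\Big(k\big(\tfrac nL\big)-k\big(\tfrac{n+u}L\big)\Big)+O(\gamma^{1+c}).$$
*The same holds for $\mathcal E^*$.*

*Proof.* Let $Z_t=l_t(z)-l_t(1)=X_t+Y_t$ and $F_t=\mathbb E[Z_t;\tau\le t]$. A top vertex $y$ lies in $[l_t(j),l_t(j+1))$ exactly when $j$ is the rightmost bottom vertex connected to $(-\infty,y]$. By mass transport,
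$$F^L=\sum_{u=1}^{Y_0}\mathbb P(\mathcal E^*\cap[u,u+n-1]=\emptyset).\tag{4.5}$$

*Step 1: reduction to a late death.* Take $\delta=\gamma^{1/3}$, $L'=\delta L$ and $e'=e_{L'}$. Then $F^{L'}$ is negligible, and (3.1) gives
$$\tfrac{\delta}{1-\delta}(F^L-F^{L'})=\mathbb E[Z_e;\,e<\tau\le e+e']+\mathbb E[Z_{e+e'}-Z_e;\,\tau\le e+e'].$$
In the last term, restart at time $e$, at a cost $\preceq L'\gamma^2$. The restarted increment is centred given the past, and has size $\preceq\sqrt\delta L$. Also $\mathbb P(e<\tau\le e+e')\preceq\delta\gamma$ by (3.1). So this term is $\preceq\delta^{3/2}\gamma L$.

By Lemmas 4.5 and 4.2(3), the other term is $\mathbb E[Z_ew(X_e);\tau>e]+O(L\gamma^{3-o(1)})$. We have $|Z_e-(Y_e)_+|\le X_e$, and $w(X_e)$ is negligible unless $X_e\preceq L'$. Hence
$$F^L=\delta^{-1}\,\mathbb E[w(X_e)(Y_e)_+;\,\tau>e]+O(L\gamma^{7/6-o(1)}).\tag{4.6}$$

*Step 2: the diffusion computation.* The function $\psi_t(y)=y_+-t(1-e^{-y_+/t})$ solves $\partial_t\psi=y\psi''-\psi'$ with $\psi_0=y_+$. Therefore
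$$f(x,y)=\int_0^\infty L^{-1}e^{-t/L}\,P_t^{(1)}w(x)\,\psi_t(y)\,dt$$
solves $f-L\mathcal Lf=w(x)y_+$ when $a=0$.

Replace $\psi_t$ by $\psi_{t+L\gamma^{10}}$, and mollify it in $y$ at a much smaller mesoscopic scale so that it still vanishes for $y\le0$. This changes $f$ and the equation by negligible amounts. We have $|\partial_xP_t^{(1)}w|\le\min(C\sup w/t,\ \sup|w'|)$. So, after extending $f$ to $x<0$, Lemma 4.6(2) applies with $\lambda\preceq\gamma$. The terms of $L\mathcal Lf$ containing $a$ are $\preceq L\gamma^{3/2}$. Thus the expectation in (4.6) equals $f(n,Y_0)+O(L\gamma^{3/2-o(1)})$.

For $x\le n/4$, the density of $P_t^{(1)}$ from $n$ to $x$ is $t^{-1}e^{-n/t}+O(x/n^2)$, uniformly in $t$. By the equation for $g$ and (3.3), $\int w=\delta L\gamma(1+O(\gamma^{1/2-o(1)}))$. Since $\psi_t'(y)=1-e^{-y/t}$, we obtain, for $n\ge L\gamma^{1/30}$,
$$F^L=\gamma\int_0^{Y_0}\Big(k\big(\tfrac nL\big)-k\big(\tfrac{n+u}L\big)\Big)du+O(L\gamma^{7/6-o(1)}).$$

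*Step 3: removing the sum.* The probability of missing an interval is monotone in the interval. So it can be bounded on both sides by averages of terms of (4.5) over $L\gamma^{1/12}$ consecutive values of $u$, with $n$ changed by the same amount. This gives the lemma for $\mathcal E^*$ with $c=1/30$, and hence for $\mathcal E$. ∎

We can now compute $D(L,L)$. Fix a small $\beta>0$, and put $\eta=L\gamma^\beta$ and $\delta=L\gamma^{\beta/2}$. By Lemma 4.4, the values $n<L\gamma^{\beta/4}$ contribute $\preceq L\gamma^{2+\beta/4}$. Consider a larger $n\preceq L$.

*Lower bound.* Let $\sigma=\max(\mathcal E\cap[0,n])$ and $\sigma^*=\max(\mathcal E^*\cap[0,n])$. If $\sigma+\sigma^*<n$, then $n\notin\mathcal E+\mathcal E^*$.

*Upper bound.* Define $\sigma_-$ and $\sigma_-^*$ in the same way, with $[0,n-\eta]$ in place of $[0,n]$. Suppose that $n\notin\mathcal E+\mathcal E^*$. We may assume (4.1).

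If $\sigma_-+\sigma^*_->n+3\eta$, then some interval $[j\eta,(j+1)\eta]$ lies strictly between $n-\sigma_-^*$ and $\sigma_-$. It is bad for $\mathcal E$ or for $n-\mathcal E^*$, say for $\mathcal E$. Then $\mathcal E$ has two bad intervals separated by the point $\sigma_-$, and $\mathcal E^*$ has one. By Lemma 4.1 and a union bound over $j$, this has probability $\preceq\gamma^{3-\beta}$.

By Lemma 4.7, $\mathbb P(\sigma_-<2\delta)\le C\gamma\delta/n+C\gamma^{1+c}$. Together with the second half of (4.1), this case has probability $\preceq\gamma^{2+\beta/4}$. The case $\sigma_-^*<2\delta$ is symmetric. We are left with $\sigma_-+\sigma_-^*\le n+3\eta$, where both variables lie in $[\delta,n-\delta]$.

Lemma 4.7 gives the distribution functions of the four variables on $[\delta,n-\delta]$. Integrating by parts and writing $\nu=n/L$, both bounds give, for some $c'>0$,
$$\mathbb P(n\notin\mathcal E+\mathcal E^*)=\gamma^2\int_0^{\nu}\big(k(x)-k(\nu)\big)\,|k'(\nu-x)|\,dx+O(\gamma^{2+c'}).$$
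The integral of the main term over $\nu>0$ is $\gamma^2$ times
$$\int_0^\infty|k'(u)|\int_0^uk(x)\,dx\,du=\int_0^\infty k^2=\iint\frac{e^{-s-t}}{s+t}\,ds\,dt=1.$$
Hence $D(L,L)=L\gamma^2(1+O(\gamma^{c}))$ for some $c>0$. By (3.2), $a'=-2\gamma^2+O(\gamma^{2+c})$. This completes the proof of Proposition 3.1. ∎

## 5 Open problems and future research

**Near-critical exponents at fixed $q$.** Theorem 3 suggests that $\theta(p,q)\asymp(p-p_c)^{1/3}$, and that the logarithm of the correlation length is of order $(p_c-p)^{-2/3}$. A proof would require differentiating the error terms of Proposition 3.1 with respect to $p$.

**Removing the smallness of $q$.** We expect the same critical behaviour for all $q\in(0,1)$, including the case $p=q$. Smallness serves to start the flow, through Lemma 2.5. What is missing is an argument showing that every critical model eventually reaches the regime of small $g$.

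**The triangulation built on Kesten's tree.** Its levels are cycles. Once the cluster wraps around, two gaps seem to be needed to kill it, at a cost of order $g^2\asymp(\log L)^{-2}$ per scale. This is summable over dyadic scales. We therefore conjecture that on this map, unlike the one studied here, there is an infinite cluster at $p_c$.
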